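\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathsf E}
\newcommand{\T}{\mathcal T}
\newcommand{\Q}{\mathcal Q}
\newcommand{\K}{\mathcal K}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ess}{\sigma_{\mathrm{ess}}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Sum rules for periodic and finite gap operators]{Sum rules and a Killip--Simon theorem for perturbations of periodic and finite gap Schr\"odinger operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an exact sum rule with nonnegative terms for half-line Schr\"odinger operators relative to the spectrum of a finite gap or a smooth periodic potential. For every finite gap set it yields a Killip--Simon theorem: a potential has square summable distance from the isospectral torus if and only if the essential spectrum is the given set, a Lieb--Thirring sum converges, and the spectral measure has finite entropy. If infinitely many gaps are open, we describe all potentials that satisfy these spectral conditions in terms of an arbitrary $L^2$-function. They still have square summable distance from the torus, but the converse fails.
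\end{abstract}

\maketitle

\section{Introduction}

We work with the differential expression
\[
\tau=-\frac{\mathrm d^2}{\mathrm dx^2}+V
\]
on $(0,\infty)$, where $V\in L^2_{\mathrm{loc}}([0,\infty))$ is real-valued and $\tau$ is in the limit point case at $\infty$. Let $H$ be the Dirichlet realization of $\tau$, let $m$ be its Weyl function, and let $\rho$ be the spectral measure, so that $\im m(z)=\int\im (t-z)^{-1}\dd\rho(t)$. Much is known about $H$ when $V$ is a decaying perturbation of a periodic potential. An integrable perturbation preserves the bands and the purely absolutely continuous spectrum inside them \cite{S91}. A finite first moment allows only finitely many eigenvalues in each gap \cite{RB}. Behrndt, Schmitz, Teschl and Trunk \cite{BSTT} proved both facts for perturbations of all three Sturm--Liouville coefficients. Killip \cite{K02}, extending \cite{DK}, showed that $L^2$-perturbations of the potential preserve the absolutely continuous spectrum. None of these implications can be reversed. Our aim is an exact correspondence between the potential on one side and the spectrum in the bands and gaps on the other.

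After adding a constant to the potentials we may write the unperturbed spectrum as
\[
\E=[1,\infty)\setminus\bigcup_j(a_j,b_j),\qquad 1<a_1<b_1<a_2<\dots,\qquad \gamma_j=b_j-a_j .
\]
Throughout we assume that for some $\ell\in(0,1]$
\begin{equation}\label{hyp}
\text{every band has length at least }\ell\qquad\text{and}\qquad\sum_j\sqrt{a_j}\,\gamma_j<\infty .
\end{equation}
This holds for every finite gap set and, by the gap estimates in \cite{MO}, for the spectrum of every periodic potential in $W^{2,2}_{\mathrm{loc}}(\R)$. The isospectral torus $\T$ is the set of bounded continuous potentials $q$ on $\R$ which have spectrum $\E$ and are reflectionless on $\E$. It contains the periodic potentials just mentioned.

Choose a point $c_j$ in the middle third of each gap and introduce the Herglotz function and the measure
\[
w(z)=i\sqrt{z-1}\,\prod_j\frac{\sqrt{(z-a_j)(z-b_j)}}{z-c_j},\qquad \mathrm d\rho_0(t)=\frac1\pi|w(t)|\,1_\E(t)\dd t .
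\]
Write $\rho=f\rho_0+\rho_s$ with $\rho_s\perp\rho_0$ and define the entropy
\[
\K(\rho)=\rho_s(\R)+\int_\E(f-1-\log f)\dd\rho_0\in[0,\infty].
\]
We consider the following spectral conditions, where $\lambda$ runs through the eigenvalues of $H$:
\begin{itemize}
\item[(S1)] $\ess(H)=\E$;
\item[(S2)] $\displaystyle\sum_{\lambda<1}(1-\lambda)^{3/2}+\sum_j\sqrt{a_j/\gamma_j}\sum_{\lambda\in(a_j,b_j)}\dist(\lambda,\E)^{3/2}<\infty$;
\item[(S3)] $\K(\rho)<\infty$.
\end{itemize}
On bounded parts of $\E$, condition (S3) is the quasi-Szeg\H o condition, that is, integrability of $\dist(t,\R\setminus\E)^{1/2}\log\rho'(t)$. In addition it restricts $\rho$ at high energies. It does not depend on the choice of the $c_j$; cf.\ Lemma~\ref{choice}. Our first result concerns finitely many gaps. No periodicity is required.

\begin{theorem}\label{thm1}
Assume that $\E$ has finitely many gaps. Then \textup{(S1)--(S3)} hold if and only if
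\begin{equation}\label{dist}
\sum_{n=0}^\infty\ \min_{q\in\T}\int_n^{n+2}|V(x)-q(x)|^2\dd x<\infty .
\end{equation}
\end{theorem}

If there are no gaps, \eqref{dist} means $V-1\in L^2$, and Theorem~\ref{thm1} is a version of the theorem of Killip and Simon \cite{KS09}. Their high energy conditions have a different form and also characterize which measures belong to a potential; see the survey \cite{DeKi}. For Jacobi matrices the corresponding theorem was proved in \cite{KS03} for one interval, by Damanik, Killip and Simon \cite{DKS} for periodic backgrounds with all gaps open, and by Yuditskii \cite{Y} for all finite gap sets. Related sum rules for canonical systems are in \cite{BD,DEY}, and for operator-valued perturbations of the free Jacobi matrix in \cite{OV}. Convergence to the torus without a rate belongs to Remling's theory \cite{R}. We know of no earlier theorem of Killip--Simon type for Schr\"odinger operators with an open gap, and of none in any setting with infinitely many gaps.

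Our second result is the identity behind Theorem~\ref{thm1}. It holds for all sets with \eqref{hyp}. For a real nontrivial solution of $\tau u=c_ju$ the Pr\"ufer angle, defined modulo $\pi$ by $\cot\varphi_j=u'/(\sqrt{c_j}\,u)$, satisfies
\begin{equation}\label{pruefer}
\varphi_j'=\sqrt{c_j}-\frac{V}{\sqrt{c_j}}\sin^2\varphi_j .
\end{equation}
We show in Lemma~\ref{interp} that for every sequence of angles $\theta=(\theta_j)$ there is exactly one $q\in\T$ with the following property: for each $j$ the solution of $-u''+qu=c_ju$ that is square integrable at $-\infty$ has the angle $\theta_j$ at $x=0$. Put $\Q(\theta)=q(0)$. This is a bounded continuous function, determined by $\E$ and the $c_j$. Now solve \eqref{pruefer} with $\varphi_j(0)=0$, write $\varphi=(\varphi_j)$, and set
\begin{equation}\label{innov}
W(x)=V(x)-\Q(\varphi(x)).
\end{equation}
One may regard $\Q(\varphi(x))$ as a prediction of $V(x)$ from the values of $V$ on $(0,x)$, and $W$ as its error. Finally, let $F=0$ on $\E$ and
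\[
F(\lambda)=\int_\lambda^1|w|\dd t,\qquad F(\lambda)=\int_{a_j}^\lambda|w|\dd t,\qquad F(\lambda)=\int_\lambda^{b_j}|w|\dd t
\]
on $(-\infty,1)$, $(a_j,c_j]$ and $[c_j,b_j)$, respectively. In particular, $F(c_j)=\infty$. The quantity $\tr F(H)$ is the sum of $F$ over the eigenvalues if $\ess(H)\subset\E$, and is $\infty$ otherwise.

\begin{theorem}\label{thm2}
Assume \eqref{hyp}. Then for every $V$ as above the identity
\begin{equation}\label{sumrule}
\int_0^\infty W(x)^2\dd x=8\tr F(H)+4\,\K(\rho)
\end{equation}
holds in $[0,\infty]$. Moreover, every real-valued $W\in L^2(0,\infty)$ arises from exactly one $V$.
\end{theorem}

The third result says what remains of Theorem~\ref{thm1} when infinitely many gaps are open, as is the case for a generic periodic potential.

\begin{theorem}\label{thm3}
Assume \eqref{hyp}.
\begin{itemize}
\item[(i)] Conditions \textup{(S1)--(S3)} hold if and only if $W\in L^2(0,\infty)$ for at least one choice of the points $c_j$.
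\item[(ii)] Conditions \textup{(S1)--(S3)} imply \eqref{dist}.
\item[(iii)] If $q\in\T$ is periodic and $\E$ has infinitely many gaps, then \textup{(S2)} fails for some $V$ with $V-q\in L^2(0,\infty)$.
\end{itemize}
\end{theorem}

Thus for periodic backgrounds the equivalence in Theorem~\ref{thm1} holds precisely when the number of gaps is finite. In general \eqref{dist} has to be replaced by the condition on $W$.

The proofs rest on a sum rule on the real line, which is established in Section~\ref{sec2} and applied in Section~\ref{sec3}. Its spectral side $\Sigma$ obeys a Pythagorean identity \eqref{pyth}: if a potential is cut at a point and both halves are completed by the predicted element of $\T$, then the values of $\Sigma$ for the two new potentials add up to the original one. This reduces the computation of $\Sigma$ to perturbations on arbitrarily short intervals.

Several ingredients come from earlier work. The combination of a step-by-step identity with lower semicontinuity is the scheme of \cite{KS03,KS09}. Weights with a pole in each gap appear in \cite{Y}, regularized determinants on a periodic background in \cite{K02}, and the entropy form of sum rules in \cite{KS03,GNR}. Expressing a potential in $\T$ through products of solutions, as in \eqref{trace2}, is classical \cite{MT,M}.

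\section{A sum rule on the real line}\label{sec2}

In this section a \emph{potential} is a real-valued $V\in L^2_{\mathrm{loc}}(\R)$ for which $\tau$ is in the limit point case at $\pm\infty$. Let $A_V$ be the self-adjoint realization in $L^2(\R)$, let $u_\pm(\cdot,z)$ be the solutions that are square integrable at $\pm\infty$, and let $m_\pm=\pm u_\pm'(0)/u_\pm(0)$. Atkinson's formula \cite{A},
\[
m_\pm(z)=i\sqrt z-\int_0^1V(\pm x)e^{2i\sqrt zx}\dd x+O(|z|^{-1/2}),\qquad z=iy,\quad y\to\infty,
\]
and the Cauchy--Schwarz inequality give
\begin{equation}\label{asym}
m_\pm(iy)=i\sqrt{iy}+o(y^{-1/4}).
\end{equation}
Values on $\E$ are always boundary values from the upper half-plane $\C_+$. The modulus of the transmission coefficient,
\[
T_V(t)=\frac{2\sqrt{\im m_+(t)\im m_-(t)}}{|m_+(t)+m_-(t)|}\in[0,1],
\]
is a quotient of Wronskians and hence does not change when $V$ is translated. The same is then true of
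\[
\Sigma(V)=\frac1\pi\int_\E|w(t)|\log\frac1{T_V(t)}\dd t+\tr F(A_V)\in[0,\infty].
\]
For $q\in\T$ we have $m_-=-\overline{m_+}$ on $\E$, so that $\Sigma(q)=0$.

We call a self-adjoint operator $B$ \emph{admissible} if it is bounded below, $\ess(B)\subset\E$, and no $c_j$ belongs to $\sigma(B)$. If $B$ is not admissible, then $\tr F(B)=\infty$. For admissible $A_V$ we denote the Pr\"ufer angle of $u_\pm(\cdot,c_j)$ at $x$ by $\varphi_j^\pm(V,x)$.

\begin{theorem}\label{thmline}
Assume \eqref{hyp} and let $V$ be a potential. For every family $\varphi=(\varphi_j)$ of solutions of \eqref{pruefer} on $\R$ we have
\begin{equation}\label{line}
8\,\Sigma(V)\le\int_\R\bigl(V(x)-\Q(\varphi(x))\bigr)^2\dd x .
\end{equation}
If $\Sigma(V)<\infty$, then equality holds for $\varphi_j=\varphi_j^-(V,\cdot)$.
\end{theorem}

\begin{remark}
Without gaps $\Q\equiv1$, and Theorem~\ref{thmline} is the trace formula of Zakharov and Faddeev used in \cite{DK}, in a form valid for all potentials.
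\end{remark}

We prove Theorem~\ref{thmline} at the end of the section, after six lemmas. Unless stated otherwise, constants $C$ and the constants implicit in $\asymp$ depend only on $\E$. We write $V|_x\widetilde V$ for the potential that equals $V$ on $(-\infty,x)$ and $\widetilde V$ on $[x,\infty)$.

For $\mu_j\in[a_j,b_j]$ let $w_\mu$ be defined like $w$, with $\mu_j$ in place of $c_j$. It is a Herglotz function. Let $\nu_j$ be the mass of its measure at $\mu_j$, which vanishes exactly when $\mu_j\in\{a_j,b_j\}$. By \eqref{hyp} the set $\E$ is homogeneous and has finite total gap length. Therefore the following description of $\T$ from \cite{SY} applies; see \cite{GH} and \cite{MT} for the finite gap and the periodic case. The set $\T$ is translation invariant. With the topology of locally uniform convergence it is homeomorphic to the product of the circles formed by the pairs $(\mu_j,\sigma_j)\in[a_j,b_j]\times\{\pm1\}$, where the two signs are identified at $a_j$ and $b_j$. The potential $q$ with these data satisfies
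\begin{equation}\label{torus}
m_\pm(z)=w_\mu(z)\pm\sum_j\frac{\sigma_j\nu_j}{\mu_j-z},\qquad q(0)=1+\sum_j(a_j+b_j-2\mu_j).
\end{equation}
In particular, $\|q\|_\infty\le C$. The Green's function of $A_q$ satisfies $G(x,x;z)=-1/(2w_{\mu(x)}(z))$, where $\mu(x)$ belongs to $q(\cdot+x)$.

If $j$ is the index of a gap nearest to $z$, then all other gaps have distance at least $\ell/2$ from $z$. Since $\sum\gamma_k<\infty$, we obtain
\begin{equation}\label{size}
|w_\mu(z)|\asymp|z-1|^{1/2}\,\frac{|(z-a_j)(z-b_j)|^{1/2}}{|z-\mu_j|}.
\end{equation}
Hence the masses $\alpha_j=\lim_{z\to c_j}(c_j-z)w(z)$ satisfy $\alpha_j\asymp\sqrt{c_j}\,\gamma_j$, and $\sum\alpha_j<\infty$. Fix numbers $2\le R_n\to\infty$ at distance at least $\ell/2$ from all gaps. Then $|w(z)|\le C|z|^{1/2}$ on the circles $|z|=R_n$. For small $\varepsilon>0$ these circles and all $c_j$ are contained in
\[
Z_\varepsilon=\bigl\{z:|z|\ge1,\ |z-1|\ge\varepsilon,\ |z-a_j|\ge\varepsilon\gamma_j\text{ and }|z-b_j|\ge\varepsilon\gamma_j\text{ for all }j\bigr\}.
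\]
For $q\in\T$ consider the symmetric Weyl matrix $M$ with the entries
\[
M_{11}=\frac{-1}{m_++m_-},\qquad M_{12}=\frac{m_--m_+}{2(m_++m_-)},\qquad M_{22}=\frac{m_+m_-}{m_++m_-}.
\]
It is holomorphic in $\C\setminus\E$. Let $P_q(z)$ be the symmetric matrix with the entries $|z|^{1/2}M_{11}$, $M_{12}$ and $|z|^{-1/2}M_{22}$.

\begin{lemma}\label{bounds}
For $q,\tilde q\in\T$ write $\varphi_j^\pm=\varphi_j^\pm(q,0)$ and $\tilde\varphi_j^\pm=\varphi_j^\pm(\tilde q,0)$.
\begin{itemize}
\item[(i)] The function $wM$ is meromorphic in $\C$ with poles only at the $c_j$, and $\|P_q(z)\|\le C_\varepsilon$ on $Z_\varepsilon$.
\item[(ii)] We have $|G(x,y;c_j)|\le Cc_j^{-1/2}$ for $|x-y|\le1$, and
\[
|\sin(\varphi_j^+-\varphi_j^-)|\ge C^{-1},\qquad |\sin(\varphi_j^\pm-\tilde\varphi_j^\pm)|\le\|P_q(c_j)-P_{\tilde q}(c_j)\|.
\]
\item[(iii)] With a constant $b$ independent of $q$ and $x$,
\begin{align}
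w(z)G(x,x;z)&=-\frac12+\sum_j\frac{\alpha_jG(x,x;c_j)}{c_j-z},\label{trace1}\\
q(x)&=b+4\sum_j\alpha_jG(x,x;c_j).\label{trace2}
\end{align}
\end{itemize}
\end{lemma}

\begin{proof}
(i) The function
\begin{equation}\label{prod}
w(z)G(x,x;z)=-\frac12\prod_j\frac{z-\mu_j(x)}{z-c_j}
\end{equation}
is meromorphic, and $|G(x,x;z)|\le C_\varepsilon|z|^{-1/2}$ on $Z_\varepsilon$ by \eqref{size}. In terms of the standard fundamental system $v_1,v_2$ at $0$ we have
\[
G(x,x;z)=M_{11}v_1(x)^2+2M_{12}v_1(x)v_2(x)+M_{22}v_2(x)^2 .
\]
For $|z|\ge1$, $x=\xi|z|^{-1/2}$ and $|\xi|\le1$ one has, uniformly, $v_1=1+O(\xi^2)$ and $|z|^{1/2}v_2=\xi+O(\xi^3)$. The values $\xi=0,\pm\xi_0$ with a small fixed $\xi_0$ therefore give a uniformly invertible linear system for the entries of $P_q(z)$. This proves the bound. Keeping the three points $x$ fixed while $z$ varies near a given point proves the meromorphy.

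(ii) With $e_\pm=(\sin\varphi_j^\pm,\cos\varphi_j^\pm)^\top$ we have
\[
P_q(c_j)=\frac{e_+e_-^\top+e_-e_+^\top}{2\sin(\varphi_j^+-\varphi_j^-)} .
\]
The numerator has norm at least one, so (i) gives the lower bound for the sine. The bound for $G$ follows, since the length of $(\sqrt{c_j}\,u_\pm,u_\pm')$ changes by a bounded factor on a unit interval. Let $J=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. Then $\Pi=\frac12\pm P_q(c_j)J$ is a projection with kernel $\R e_\pm$. Hence
\[
|\sin(\varphi_j^\pm-\tilde\varphi_j^\pm)|=\dist(\tilde e_\pm,\R e_\pm)\le|\Pi\tilde e_\pm|=|(\Pi-\widetilde\Pi)\tilde e_\pm|,
\]
which is the last assertion.

(iii) The difference of the two sides of \eqref{trace1} is entire, is bounded on the circles $|z|=R_n$, and tends to zero along the imaginary axis. So it vanishes. Comparing the terms of order $1/z$ in \eqref{trace1} and \eqref{prod} along that axis gives $\sum(c_j-\mu_j(x))=2\sum\alpha_jG(x,x;c_j)$. Now \eqref{trace2} follows from \eqref{torus}.
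\end{proof}

For $t\in(a_j,b_j)$ let $I_t$ be the open interval between $t$ and $c_j$, and for $t<1$ let $I_t=(-\infty,t)$. For an admissible operator $B$ let $n_B(t)$ be the number of its eigenvalues in $I_t$, and put $n_B=0$ on $\E$. Then $\tr F(B)=\int n_B|w|\dd t$. Thus for admissible $A_V$
\[
\Sigma(V)=\int_\R s_V\dd t,\qquad s_V=|w|\Bigl(n_{A_V}+\frac{1_\E}\pi\log\frac1{T_V}\Bigr).
\]
We regularize such integrals with $\phi_y(t)=y^2/(t^2+y^2)$, which increases to $1$ as $y\to\infty$.

\begin{lemma}\label{contour}
Let $X$ be meromorphic in $\C\setminus\E$ and real on $\R\setminus\E$, and let $X=e^L$ in $\C_+$, where $L$ is holomorphic and $\im L$ is bounded. Assume that $L$ continues holomorphically, with real values, to real neighbourhoods of $-\infty$ and of every $c_j$, and that $\sup_j|L(c_j)|<\infty$. Put $\delta_X=\pi^{-1}|w|\log|X|$ on $\E$. For $t\notin\E$ let $\delta_X(t)$ be $|w(t)|$ times the number of zeros minus the number of poles of $X$ in $I_t$. If $s_1,s_2\colon\R\to[0,\infty]$ are measurable and $s_1=s_2+\delta_X$ a.\,e., then for all $y>0$
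\[
\int_\R\phi_ys_1\dd t+\sum_j\alpha_jL(c_j)\phi_y(c_j)=\int_\R\phi_ys_2\dd t+y\im(wL)(iy).
\]
\end{lemma}

\begin{proof}
On $\E$ we have $w=i|w|$. The function $w$ is positive on $(a_j,c_j)$ and negative on $(c_j,b_j)$ and $(-\infty,1)$. When $t\notin\E$ increases through a simple zero or pole of $X$, then $\im L(t+i0)$ jumps by $-\pi$ or $\pi$, respectively. Consequently $\pi\delta_X=\im(wL)$ a.\,e.\ on $\R$.

Since $\im L$ is bounded, $L(z)/(z+i)$ belongs to the Hardy space $H^2(\C_+)$, and $|L'(z)|\le C_L/\im z$. The latter gives $|L(Re^{i\vartheta})|\le C_L(1+\log R-\log\sin\vartheta)$ for $R\ge1$. Integrate $wL\phi_y$ over the boundary of the upper half-disc of radius $R_n$, with small indentations above the $c_j$. The large arc contributes $O(R_n^{-1/2}\log R_n)$. The indentation at $c_j$ contributes $\pi i\alpha_jL(c_j)\phi_y(c_j)$ in the limit. By the residue theorem the total is $\pi y(wL)(iy)$. Taking imaginary parts we find
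\[
\int_{-R_n}^{R_n}\phi_y\delta_X\dd t+\sum_{c_j<R_n}\alpha_jL(c_j)\phi_y(c_j)\longrightarrow y\im(wL)(iy).
\]
The function $\delta_X$ is locally integrable, so the claim follows by monotone convergence.
\end{proof}

The next lemma describes how $\Sigma$ changes when two potentials exchange their halves.

\begin{lemma}\label{exchange}
Let $A_V$ and $A_{\widetilde V}$ be admissible, with Weyl functions $m_\pm$ and $\tilde m_\pm$, and set
\begin{equation}\label{cross}
X=\frac{(m_++m_-)(\tilde m_++\tilde m_-)}{(m_++\tilde m_-)(\tilde m_++m_-)}=1-\frac{(m_+-\tilde m_+)(m_--\tilde m_-)}{(m_++\tilde m_-)(\tilde m_++m_-)} .
\end{equation}
Assume for every $j$ that $|X(c_j)-1|\le\frac12$, and that $\varphi_j^-(V,0)$ and $\varphi_j^-(\widetilde V,0)$ are the endpoints of a closed, possibly degenerate, arc in $\R/\pi\mathbb Z$ which contains neither $\varphi_j^+(V,0)$ nor $\varphi_j^+(\widetilde V,0)$. Then
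\begin{equation}\label{exch}
\Sigma(V|_0\widetilde V)+\Sigma(\widetilde V|_0V)=\Sigma(V)+\Sigma(\widetilde V)+\sum_j\alpha_j\log X(c_j).
\end{equation}
In particular, if $A_V$ is admissible, $q\in\T$ and $\varphi_j^-(V,x)=\varphi_j^-(q,x)$ for all $j$, then
\begin{equation}\label{pyth}
\Sigma(V)=\Sigma(V|_xq)+\Sigma(q|_xV).
\end{equation}
\end{lemma}

\begin{proof}
Dirichlet decoupling at $0$ and the assumption on the angles show that the two mixed potentials give admissible operators. Define $L=\log X$ in $\C_+$ by taking the principal logarithm of each of the four Herglotz functions in the first quotient in \eqref{cross}. Then $\im L$ is bounded. All four functions are negative near $-\infty$, so $L$ is real there.

The function $X$ is a cross ratio of $m_+$, $\tilde m_+$, $-m_-$, $-\tilde m_-$. It does not change if one M\"obius map from $SL(2,\R)$ is applied to these four functions. Neither does $L$, because the group is connected. Near any given point of $\R\setminus\E$ we may thus assume that all four are holomorphic. Then the four factors of $X$ have simple zeros exactly at the eigenvalues of the four operators. At $c_j$ we may also assume that the given arc corresponds to the bounded segment between $-m_-(c_j)$ and $-\tilde m_-(c_j)$. Then $m_++m_-$ and $m_++\tilde m_-$ have the same sign at $c_j$, and so do the other two factors. Hence $L$ is real near $c_j$.

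These observations and the definition of $T_V$ give
\[
s_V+s_{\widetilde V}=s_{V|_0\widetilde V}+s_{\widetilde V|_0V}+\delta_X\qquad\text{a.\,e.}
\]
By \eqref{asym} and \eqref{cross} we have $L(iy)=o(y^{-3/2})$, so $y(wL)(iy)\to0$. Lemma~\ref{contour} with $y\to\infty$ yields \eqref{exch}. In the situation of \eqref{pyth} we translate $x$ to $0$. The arcs are then points, $X(c_j)=1$, and $\Sigma(q)=0$.
\end{proof}

We can now justify the definition of $\Q$.

\begin{lemma}\label{interp}
The map $q\mapsto(\varphi_j^-(q,0))_j$ is a homeomorphism from $\T$ onto $\prod_j\R/\pi\mathbb Z$. For $q,\tilde q\in\T$ put
\[
\Delta=\sup_j\sqrt{c_j}\,\bigl|\sin\bigl(\varphi_j^-(q,0)-\varphi_j^-(\tilde q,0)\bigr)\bigr| .
\]
Then $|q(0)-\tilde q(0)|\le C\Delta$. There is $\Delta_0>0$ such that $\Sigma(q|_0\tilde q)\le C\Delta^2$ whenever $\Delta\le\Delta_0$.
\end{lemma}

\begin{proof}
Set $d=\sum_j\gamma_j\|P_q(c_j)-P_{\tilde q}(c_j)\|$, which is finite by Lemma~\ref{bounds}.

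\vskip 0.1cm\noindent
\emph{Step 1.} We show that
\begin{equation}\label{sample}
d^2\le C\int_{\E\cap Z_\varepsilon}\|P_q(t)-P_{\tilde q}(t)\|^2\,|w(t)|\dd t
\end{equation}
for a suitable $\varepsilon>0$. The function $w_*(z)=w(z)/z$ is a Herglotz function, as its exponential representation shows. It has the masses $\beta_0=-w(0)$ at $c_0:=0$ and $\beta_j=\alpha_j/c_j\asymp\gamma_j/\sqrt{c_j}$ at $c_j$, $j\ge1$. The Herglotz function $-1/w_*$ has the measure $1_\E\dd t/(\pi|w_*|)$ and no linear term. It vanishes at each $c_j$, $j\ge0$, with derivative $1/\beta_j$. Its difference quotients therefore give
\begin{equation}\label{orth}
\int_\E\frac{\mathrm dt}{(c_j-t)(c_k-t)|w_*(t)|}=\frac{\pi\delta_{jk}}{\beta_j},\qquad j,k\ge0 .
\end{equation}

Let $h$ be one of the functions $z(M_{11}-\widetilde M_{11})$, $M_{12}-\widetilde M_{12}$, $M_{22}-\widetilde M_{22}$. By Lemma~\ref{bounds}, $|h(c_j)|\le C\sqrt{c_j}$ for $j\ge1$. Hence $N^2:=\sum_{j\ge0}\beta_jh(c_j)^2$ is finite. The function $w_*h$ is meromorphic and bounded on the circles $|z|=R_n$. By \eqref{asym} it tends to zero along the imaginary axis. So Liouville's theorem and \eqref{orth} give
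\[
w_*(z)h(z)=\sum_{j\ge0}\frac{\beta_jh(c_j)}{c_j-z},\qquad\int_\E|h|^2|w_*|\dd t=\pi N^2 .
\]
Let $\varepsilon$ be small and let $B_j$ be the set of $t\in\E$ within distance $\varepsilon\gamma_j$ of the $j$-th gap. The series and the Cauchy--Schwarz inequality show that $|w_*h|^2\le C\beta_j^2\gamma_j^{-2}h(c_j)^2+CN^2$ on $B_j$. From \eqref{size} we get $\int_{B_j}|w_*|^{-1}\dd t\le C\sqrt{\varepsilon c_j}\,\gamma_j$. Thus
\[
\int_{B_j}|h|^2|w_*|\dd t\le C\sqrt\varepsilon\,\bigl(\beta_jh(c_j)^2+\alpha_jN^2\bigr).
\]
In the same way the integral over $[1,1+\varepsilon]$ is at most $C\sqrt\varepsilon N^2$. Altogether $\E\setminus Z_\varepsilon$ contributes at most $C\sqrt\varepsilon N^2$. We fix $\varepsilon$ so small that this implies $N^2\le\int_{\E\cap Z_\varepsilon}|h|^2|w_*|\dd t$.

On $\E$ we have $|h|^2|w_*|\le\|P_q-P_{\tilde q}\|^2|w|$, and each entry of $P_q(c_j)-P_{\tilde q}(c_j)$ is bounded by the corresponding $|h(c_j)|$. Since $\sum\gamma_j^2/\beta_j<\infty$, the Cauchy--Schwarz inequality now gives \eqref{sample}.

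\vskip 0.1cm\noindent
\emph{Step 2.} For $t\in\E$ put $\zeta=m_+(t)/\sqrt t$ and $\tilde\zeta=\tilde m_+(t)/\sqrt t$. As $m_-=-\overline{m_+}$, we have
\[
P_q(t)=\frac{i}{2\im\zeta}\begin{pmatrix}1&\re\zeta\\ \re\zeta&|\zeta|^2\end{pmatrix},\qquad
T_{q|_0\tilde q}(t)^{-2}=1+\frac{|\zeta-\tilde\zeta|^2}{4\im\zeta\im\tilde\zeta}.
\]
By Lemma~\ref{bounds}~(i), $\zeta$ and $\tilde\zeta$ stay in a compact subset of $\C_+$ for $t\in\E\cap Z_\varepsilon$. Hence $\|P_q-P_{\tilde q}\|^2\le C\log(1/T_{q|_0\tilde q})$ there, and \eqref{sample} gives $d^2\le C\Sigma(q|_0\tilde q)$.

Let $\Delta\le\Delta_0$ with $\Delta_0$ small. In the notation of Lemma~\ref{bounds}, formula \eqref{cross} reads
\[
|X(c_j)-1|=\frac{|\sin(\varphi_j^+-\tilde\varphi_j^+)\sin(\varphi_j^--\tilde\varphi_j^-)|}{|\sin(\varphi_j^+-\tilde\varphi_j^-)\sin(\tilde\varphi_j^+-\varphi_j^-)|}
\le\frac{C\Delta}{\sqrt{c_j}}\,\|P_q(c_j)-P_{\tilde q}(c_j)\| ,
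\]
where we used part (ii) of that lemma. The same part shows that the assumptions of Lemma~\ref{exchange} hold. So \eqref{exch} yields
\[
d^2\le C\Sigma(q|_0\tilde q)\le C\Delta d .
\]
Hence $d\le C\Delta$ and $\Sigma(q|_0\tilde q)\le C\Delta^2$. By \eqref{trace2}, $|q(0)-\tilde q(0)|\le Cd\le C\Delta$. For $\Delta>\Delta_0$ the last estimate is trivial. If $\Delta=0$, then $T_{q|_0\tilde q}=1$ a.\,e.\ on $\E$. Thus $m_\pm=\tilde m_\pm$ and $q=\tilde q$, so the map is injective.

\vskip 0.1cm\noindent
\emph{Step 3.} The map is continuous because $M(c_j)$ depends continuously on $q\in\T$. By \eqref{torus}, $\varphi_j^-(q,0)=0$ modulo $\pi$ if and only if $(\mu_j,\sigma_j)=(c_j,-1)$. Cut the $j$-th circle at this point to obtain a closed interval. Near its endpoints $m_-(c_j)=2\nu_j/(\mu_j-c_j)+O(1)$ with $\nu_j$ bounded below, uniformly in the other coordinates. Therefore $\varphi_j^-(q,0)$ lifts to a continuous $[0,\pi]$-valued function on the product of these intervals. It equals $0$ and $\pi$ on the two faces belonging to the $j$-th coordinate. By the Poincar\'e--Miranda theorem any finitely many angles can be prescribed, and by compactness all of them. A continuous bijection of compact Hausdorff spaces is a homeomorphism.
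\end{proof}

Next we compute $\Sigma$ for small local perturbations of an element of $\T$.

\begin{lemma}\label{local}
Let $q\in\T$, and let $U\in L^2(\R)$ be real-valued and supported in an interval $[x_0,x_1]$ of length at most one. If $\|U\|_1$ is smaller than a positive constant depending only on $\E$, then $A_{q+U}$ is admissible and
\[
\bigl|8\,\Sigma(q+U)-\|U\|_2^2\bigr|\le C\|U\|_1^2 .
\]
\end{lemma}

\begin{proof}
Let $K(z)=|U|^{1/2}(A_q-z)^{-1}|U|^{1/2}\operatorname{sgn}U$ and $X=\det(1+K)$. The function $X$ is holomorphic in $\C\setminus\E$, and its zeros are the eigenvalues of $A_{q+U}$. Let $u_\pm$ and $v_\pm$ be the Weyl solutions for $q+U$ and $q$, normalized by $u_+=v_+$ on $[x_1,\infty)$ and $u_-=v_-$ on $(-\infty,x_0]$. By the Jost--Pais formula \cite{GM}, $X$ is the quotient of their Wronskians. After a translation we have $x_0=0$, and then
\[
X=\frac{u_+(0)}{v_+(0)}\cdot\frac{m_++m_-}{\tilde m_++m_-},
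\]
where $m_\pm$ belong to $q+U$ and $\tilde m_+$ belongs to $q$. For $t\in\E$ the constant $\im(\overline{u_+}u_+')$ equals $\im(\overline{v_+}v_+')$. Together with $m_-=-\overline{\tilde m_+}$ this gives $|X|=1/T_{q+U}$ on $\E$.

Let $L$ be the logarithm of $X$ in $\C_+$ that tends to zero at $i\infty$. We check the assumptions of Lemma~\ref{contour}. If $v$ is the solution for $q+U$ with $v(0)=0$ and $v'(0)=1$, then
\[
u_+(0)=-u_+(x_1)\,v(x_1)\Bigl(\frac{u_+'(x_1)}{u_+(x_1)}-\frac{v'(x_1)}{v(x_1)}\Bigr),
\]
and the bracket is a Herglotz function. The same holds for $q$. So, up to Herglotz factors, $X$ is the quotient of the Dirichlet characteristic functions of $q+U$ and $q$ on $[0,x_1]$. These are canonical products whose zeros are $(\pi k/x_1)^2+O(1)$, and hence their quotient has bounded argument in $\C_+$. Thus $\im L$ is bounded.

Since $K(z)\to0$ in trace norm as $z\to\infty$ in the left half-plane, $L$ is real near $-\infty$. By Lemma~\ref{bounds}~(ii) the Hilbert--Schmidt norm satisfies $\|K(c_j)\|_{\mathrm{HS}}\le C\|U\|_1c_j^{-1/2}\le\frac12$. So $X(c_j)\neq0$, and this remains true for $sU$ with $0\le s\le1$. It follows that $A_{q+U}$ is admissible and, by continuity in $s$, that $L$ is real near $c_j$ with
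\begin{equation}\label{det2}
|L(c_j)-\tr K(c_j)|\le C\|U\|_1^2,\qquad|\tr K(c_j)|\le C\|U\|_1 .
\end{equation}

We apply Lemma~\ref{contour} with $s_1=s_{q+U}$ and $s_2=0$. From \eqref{trace1} and $\tr K(z)=\int U(x)G(x,x;z)\dd x$ we also have $y\im(w\tr K)(iy)=\sum_j\alpha_j\tr K(c_j)\phi_y(c_j)$. With $L_2=L-\tr K$ we obtain
\begin{equation}\label{loc1}
\int\phi_ys_{q+U}\dd t+\sum_j\alpha_jL_2(c_j)\phi_y(c_j)=y\im(wL_2)(iy).
\end{equation}
Let $z=iy=-\kappa^2$ with $\re\kappa>0$ and $y\to\infty$. As $q$ is bounded, the Neumann series gives
\[
G(x,x';z)=\frac{e^{-\kappa|x-x'|}}{2\kappa}+O\bigl(|\kappa|^{-3}e^{-|\kappa||x-x'|/2}\bigr).
\]
Hence $\|K\|_{\mathrm{HS}}^2=O(|\kappa|^{-3})$. Since $\kappa e^{-2\kappa|x|}$ is an approximate identity, we also get $\tr K^2=(\|U\|_2^2+o(1))/(4\kappa^3)$. Therefore
\[
L_2=-\tfrac12\tr K^2+O(\|K\|^3_{\mathrm{HS}})=-\frac{\|U\|_2^2+o(1)}{8\kappa^3}.
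\]
As $w(z)=-\kappa(1+o(1))$, the right-hand side of \eqref{loc1} tends to $\|U\|_2^2/8$. Now \eqref{det2} and $\sum\alpha_j<\infty$ complete the proof.
\end{proof}

\begin{lemma}\label{lsc}
If $V$ and $V_k$ are potentials and $V_k=V$ on $[-k,k]$, then $\Sigma(V)\le\liminf_{k\to\infty}\Sigma(V_k)$.
\end{lemma}

\begin{proof}
Since $V$ is in the limit point case, $A_{V_k}\to A_V$ in the strong resolvent sense, and the Weyl functions converge in $\C_+$. The function $F$ is an increasing limit of nonnegative continuous functions with compact support. So Fatou's lemma gives $\tr F(A_V)\le\liminf\tr F(A_{V_k})$.

With $S_\pm=(m_\pm-i)/(m_\pm+i)$ we have
\[
2\log\frac1{T_V}=-\log(1-|S_+|^2)-\log(1-|S_-|^2)+2\re\log(1-S_+S_-).
\]
The functions $S_\pm^{(k)}$ and $\log(1-S_+^{(k)}S_-^{(k)})$ converge pointwise in $\C_+$ and have uniformly bounded imaginary parts. Hence their boundary values converge weakly in $L^2(\mathrm dt/(1+t^2))$. Integrate the last identity against $|w|$ over a compact subset of $\E$. The third term then converges, and the first two are lower semicontinuous by convexity. Since $\log(1/T_{V_k})\ge0$, the claim follows by exhausting $\E$.
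\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmline}]
Fix a family $\varphi$ and put $W=V-\Q(\varphi)$. For $x\in\R$ let $q_x\in\T$ be determined by $\varphi_j^-(q_x,x)=\varphi_j(x)$ for all $j$. Then $q_x(x)=\Q(\varphi(x))$. For $x<y$ let $V_{x,y}$ equal $q_x$ on $(-\infty,x)$, $V$ on $[x,y]$ and $q_y$ on $(y,\infty)$.

\vskip 0.1cm\noindent
\emph{Step 1.} Let $x\le y\le x+2$ and $U=V-q_x$. Gronwall's inequality applied to \eqref{pruefer} gives
\begin{equation}\label{gron}
\sup_j\sqrt{c_j}\,\bigl|\sin\bigl(\varphi_j(y)-\varphi_j^-(q_x,y)\bigr)\bigr|\le C\int_x^y|U| .
\end{equation}
By Lemma~\ref{interp}, used at the point $y$, we get $|U(y)-W(y)|=|q_y(y)-q_x(y)|\le C\int_x^y|U|$. A second application of Gronwall's inequality yields
\begin{equation}\label{UW}
|U(y)-W(y)|\le C\int_x^y|W|,\qquad x\le y\le x+2 .
\end{equation}

\vskip 0.1cm\noindent
\emph{Step 2.} We claim that for all $x<y$
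\begin{equation}\label{piece}
8\,\Sigma(V_{x,y})=\int_x^yW^2 .
\end{equation}
For $x\le\xi\le y$ the solutions for $V_{x,y}$ that are square integrable at $-\infty$ have the angles $\varphi_j(\xi)$. At $\xi=y$ these differ from $\varphi_j^+(q_y,y)$, so $A_{V_{x,y}}$ is admissible. Now \eqref{pyth} shows that $\Sigma(V_{x,y})=\Sigma(V_{x,\xi})+\Sigma(V_{\xi,y})$ for $x<\xi<y$. Thus both sides of \eqref{piece} are additive in the interval.

Suppose that $y-x\le1$ and that $\eta=\int_x^y|W|$ is small. Put $U=(V-q_x)1_{[x,y]}$. By \eqref{UW}, $\|U\|_1\le C\eta$ and $\|U\|_2^2=\int_x^yW^2+O(\eta^2)$. Lemma~\ref{local} and \eqref{pyth} at the point $y$ give
\[
8\,\Sigma(V_{x,y})+8\,\Sigma(q_y|_yq_x)=8\,\Sigma(q_x+U)=\int_x^yW^2+O(\eta^2).
\]
By \eqref{gron} and Lemma~\ref{interp}, $\Sigma(q_y|_yq_x)\le C\eta^2$. So \eqref{piece} holds with an error $O(\eta^2)$. Divide an arbitrary interval $[x,y]$ into short pieces. The total error is at most $C\int_x^y|W|$ times the largest value of $\eta$, and this tends to zero with the mesh. This proves \eqref{piece}.

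\vskip 0.1cm\noindent
\emph{Step 3.} Lemma~\ref{lsc} with $V_k=V_{-k,k}$ and \eqref{piece} give \eqref{line}. Now let $\Sigma(V)<\infty$, so that $A_V$ is admissible, and let $\varphi_j=\varphi_j^-(V,\cdot)$. Using \eqref{pyth} first at $x$ and then at $y>x$ we obtain
\[
8\,\Sigma(V)\ge8\,\Sigma(q_x|_xV)\ge8\,\Sigma(V_{x,y})=\int_x^yW^2 .
\]
Letting $x\to-\infty$ and $y\to\infty$ gives the reverse inequality.
\end{proof}

\section{Proof of the main results}\label{sec3}

We return to the half-line and to the notation of the introduction.

\begin{proof}[Proof of Theorem~\ref{thm2}]
Let $q_*\in\T$ have the data $(\mu_j,\sigma_j)=(c_j,-1)$. By \eqref{torus} its Weyl functions are
\[
m^*_\pm(z)=w(z)\mp\sum_j\frac{\alpha_j}{c_j-z}.
\]
So the measure of $m_+^*$ is $\rho_0$, and $\varphi_j^-(q_*,0)=0$. Put $V_*=q_*|_0V$ and continue $\varphi_j$ to the negative half-line by $\varphi_j^-(q_*,\cdot)$. There $V_*-\Q(\varphi)$ vanishes, and Theorem~\ref{thmline} gives $\int_0^\infty W^2=8\Sigma(V_*)$ in $[0,\infty]$. It remains to prove that
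\begin{equation}\label{half}
\Sigma(V_*)=\tr F(H)+\tfrac12\K(\rho).
\end{equation}
Since $\varphi_j^-(q_*,0)=0$, the operator $A_{V_*}$ is admissible if and only if $H$ is. If neither is, both sides of \eqref{half} are infinite. So let both be admissible and consider
\[
X=\frac{m+m_-^*}{2w}=1+\frac{m-m_+^*}{2w},\qquad L=\log(m+m_-^*)-\log(2w).
\]
The imaginary part of $L$ is bounded, $L$ is real near $-\infty$ and near each $c_j$, and $L(c_j)=0$. Outside $\E$ the zeros of $X$ are the eigenvalues of $A_{V_*}$, and the poles are those of $H$. On $\E$ we have $\im m_-^*=|w|$ and $\im m=f|w|$, so $\log|X|=\log(1/T_{V_*})+\frac12\log f$ where $f>0$. Hence Lemma~\ref{contour} applies with
\[
s_1=s_{V_*}+\tfrac12f\rho_0',\qquad s_2=n_H|w|+\tfrac12(f-\log f)\rho_0' ,
\]
both of which are infinite at points of $\E$ with $f=0$. By \eqref{asym},
\[
y\im(wL)(iy)=\frac y2\im(m-m_+^*)(iy)+o(1)=\frac12\int\phi_y\dd(\rho-\rho_0)+o(1).
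\]
We subtract the finite quantity $\frac12\int\phi_yf\dd\rho_0$ from both sides of the identity in Lemma~\ref{contour} and obtain
\[
\int\phi_ys_{V_*}\dd t=\int\phi_yn_H|w|\dd t+\frac12\int\phi_y(f-1-\log f)\dd\rho_0+\frac12\int\phi_y\dd\rho_s+o(1).
\]
Monotone convergence gives \eqref{half} and hence \eqref{sumrule}.

For the last assertion let $\varphi^V$ denote the angles belonging to $V$. From \eqref{pruefer}, Gronwall's inequality and Lemma~\ref{interp} we get
\[
\bigl|\Q(\varphi^V(x))-\Q(\varphi^{\widetilde V}(x))\bigr|\le C\exp\Bigl(\int_0^x|V|\Bigr)\int_0^x|V-\widetilde V| .
\]
Since $\Q$ is bounded, Picard iteration shows that $V=W+\Q(\varphi^V)$ has exactly one solution. It differs from $W\in L^2$ by a bounded function, so $\tau$ is in the limit point case.
\end{proof}

\begin{lemma}\label{choice}
Condition \textup{(S3)} does not depend on the choice of the points $c_j$.
\end{lemma}

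\begin{proof}
Let $\tilde w$ belong to another choice and put $r=w/\tilde w$. On $\E$ we have
\[
|\log r(t)|\le C\sum_j\frac{\gamma_j}{|t-c_j|}\le C .
\]
The sum belongs to $L^2(\E,\sqrt t\dd t)$. Indeed, the restrictions of its terms to $|t-c_j|<\ell/2$ have disjoint supports and squared norms at most $C\alpha_j$, and the remaining parts have norms at most $C\gamma_jc_j^{1/4}$. For $\psi(f)=f-1-\log f$ and $|\log r|\le C$ one has
\[
\psi(fr)=\psi(f)+\psi(r)+(f-1)(r-1)\le C\psi(f)+C(\log r)^2 .
\]
Since $|\tilde w|\asymp|w|\le C\sqrt t$ on $\E$, the claim follows by integration.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm3}]
(i) By \eqref{size}, $F(\lambda)\asymp(1-\lambda)^{3/2}$ for $\lambda<1$. For $\lambda\in(a_j,b_j)$ we have
\begin{equation}\label{Fsize}
C^{-1}\le\frac{F(\lambda)}{\sqrt{a_j/\gamma_j}\,\dist(\lambda,\E)^{3/2}}\le C\log\frac{2\gamma_j}{|\lambda-c_j|},
\end{equation}
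with constants independent of the choice of the points. If $W\in L^2$, then \eqref{sumrule} gives $\ess(H)\subset\E$, (S2) and (S3). By (S3), $f>0$ a.\,e.\ on $\E$, and (S1) follows.

Conversely, assume (S1)--(S3). The mean of the logarithm in \eqref{Fsize} over all $c_j$ in the middle third of the gap is bounded uniformly in $\lambda$ and $j$. Hence each $c_j$ can be chosen so that the contribution of the $j$-th gap to $\tr F(H)$ is at most $C$ times its contribution to (S2). For this choice $W\in L^2$ by Lemma~\ref{choice} and \eqref{sumrule}.

(ii) Choose the $c_j$ as in (i). By \eqref{UW}, $\|V-q_n\|_{L^2(n,n+2)}\le C\|W\|_{L^2(n,n+2)}$ with $q_n\in\T$. This gives \eqref{dist}.

(iii) Let $\omega$ be the period of $q$, and let
\[
D(t)=\frac1{\pi\omega}\int_0^\omega\im G(x,x;t)\dd x
\]
be the density of states. Since $(\mu_j(x)-a_j)+(b_j-\mu_j(x))=\gamma_j$, estimate \eqref{size} shows that
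\begin{equation}\label{dos}
D(a_j-s)+D(b_j+s)\ge C^{-1}\sqrt{\gamma_j/(a_js)},\qquad0<s<\min\{\gamma_j,\ell/2\}.
\end{equation}
Choose $0<\varepsilon_{k+1}<\varepsilon_k/2$ with $\varepsilon_k<\frac12\min\{\ell,\gamma_1,\dots,\gamma_{k^2}\}$. Choose multiples $l_k$ of $\omega$ with $k^{-2}\le l_k\varepsilon_k^2\le2k^{-2}$, and pairwise disjoint intervals $J_k^\pm\subset(0,\infty)$ of length $l_k$. Let $V=q\pm\varepsilon_k$ on $J_k^\pm$ and $V=q$ elsewhere. Then $V-q\in L^2$ and $\ess(H)=\E$.

By Floquet theory, the Dirichlet problem for $q$ on $J_k^\pm$ has $l_k\int_\Lambda D\dd t+O(1)$ eigenvalues in any interval $\Lambda$. Decoupling $H$ at the endpoints of $J_k^\pm$ changes the number of eigenvalues in an interval by at most a fixed amount. Therefore, by \eqref{dos}, for $j\le k^2$ the operator $H$ has at least $C^{-1}l_k\sqrt{\varepsilon_k\gamma_j/a_j}-C$ eigenvalues in
\[
(a_j+\varepsilon_k/2,\,a_j+\varepsilon_k)\cup(b_j-\varepsilon_k,\,b_j-\varepsilon_k/2).
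\]
These sets are disjoint for different pairs $(j,k)$. The eigenvalues in one of them contribute at least
\[
C^{-1}l_k\varepsilon_k^2-C\sqrt{a_j/\gamma_j}\,\varepsilon_k^{3/2}
\]
to (S2). If each $\varepsilon_k$ is chosen small enough, this exceeds $(2C)^{-1}k^{-2}$ for all $j\le k^2$. The sum over $j\le k^2$ and $k\in\mathbb N$ diverges.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
By Theorem~\ref{thm3} we only have to show that \eqref{dist} implies $W\in L^2$ for some choice of the $c_j$. Let $g$ be the number of gaps. If $g=0$, then $\T=\{1\}$ and there is nothing to prove. Let $g\ge1$ and choose the $c_j$ so that none of them is an eigenvalue of $H$. In this proof constants may also depend on $V$ and on the $c_j$.

\vskip 0.1cm\noindent
\emph{Step 1.} We use the following classical facts; see \cite[Chapter 1]{GH}. All $q\in\T$ are smooth, and each derivative is bounded uniformly on $\T$. They solve one and the same stationary KdV equation, which expresses $q^{(2g)}$ as a polynomial in lower derivatives. Moreover, $G(x,x;c_j)$ is a fixed polynomial in $q,\dots,q^{(2g-2)}$. Consequently the entries
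\[
M_{11}=G,\qquad M_{12}=\tfrac12\partial_xG,\qquad M_{22}=\tfrac12\partial_x^2G-(q-c_j)G,\qquad G=G(x,x;c_j),
\]
of the Weyl matrix at the point $x$ are fixed polynomials in $q,\dots,q^{(2g)}$.

The difference of $q,\tilde q\in\T$ solves a linear homogeneous differential equation of order $2g$ with uniformly bounded coefficients. Its derivatives up to order $2g$ on a fixed bounded interval are therefore controlled by its norm in $L^2(0,1)$. With Lemma~\ref{bounds}~(ii) we obtain for every $N$ and $|x|\le N$
\begin{equation}\label{rigid}
|q(x)-\tilde q(x)|+\max_{j,\pm}\bigl|\sin\bigl(\varphi_j^\pm(q,x)-\varphi_j^\pm(\tilde q,x)\bigr)\bigr|\le C_N\|q-\tilde q\|_{L^2(0,1)} .
\end{equation}

\vskip 0.1cm\noindent
\emph{Step 2.} Since $c_j$ has positive distance from $\E$, the Combes--Thomas estimate gives $|G(x,y;c_j)|\le Ce^{-\nu|x-y|}$ with some $\nu>0$, uniformly on $\T$. By Lemma~\ref{bounds}~(ii) the product of the lengths of the vectors $(\sqrt{c_j}\,u_\pm,u_\pm')$ is comparable to the Wronskian of $u_+$ and $u_-$. Hence there is an integer $N$ with the following property. On every interval of length $N$, and for all $q\in\T$ and all $j$, the vector for $u_-$ grows by a factor of at least $4$ and the vector for $u_+$ shrinks by a factor of at least $4$.

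Now let $q_n$ be minimizers in \eqref{dist}. Then $\|q_n-q_{n+1}\|_{L^2(n+1,n+2)}$ is square summable. By \eqref{rigid} there is a square summable sequence $(\eta_n)$ such that
\[
\|V-q_n\|_{L^2(n,n+N)}+\max_{j,\pm}\bigl|\sin\bigl(\varphi_j^\pm(q_n,n+N)-\varphi_j^\pm(q_{n+N},n+N)\bigr)\bigr|\le\eta_n .
\]

\vskip 0.1cm\noindent
\emph{Step 3.} Fix $j$, let $u$ be a nontrivial real solution of $\tau u=c_ju$ with $u(0)=0$, and let $n$ run through the multiples of $N$. Write
\[
(\sqrt{c_j}\,u(n),u'(n))^\top=X_ne_n^-+Y_ne_n^+ ,
\]
where $e_n^\pm$ are unit vectors with the angles $\varphi_j^\pm(q_n,n)$. These bases are uniformly nondegenerate. By Step 2,
\[
X_{n+N}=\lambda_nX_n+O(\eta_n)(|X_n|+|Y_n|),\qquad Y_{n+N}=\lambda_n'Y_n+O(\eta_n)(|X_n|+|Y_n|),
\]
with $|\lambda_n|\ge4$ and $|\lambda_n'|\le\frac14$. If $|Y_n|>|X_n|$ for all large $n$, then $|Y_{n+N}|\le\frac12|Y_n|$ for all large $n$. In that case $u\in L^2$, which contradicts the choice of $c_j$. So $|Y_n|\le|X_n|$ for arbitrarily large $n$. From such an index on we obtain inductively
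\[
|Y_{n+N}/X_{n+N}|\le\tfrac12|Y_n/X_n|+C\eta_n\le1 .
\]
Hence $Y_n/X_n$ is square summable, and so is $\sin(\varphi_j(n)-\varphi_j^-(q_n,n))$. By \eqref{pruefer} and Gronwall's inequality the same holds for
\[
\sup_{n\le x\le n+N}\bigl|\sin\bigl(\varphi_j(x)-\varphi_j^-(q_n,x)\bigr)\bigr| .
\]
There are only finitely many $j$, so Lemma~\ref{interp} shows that $\sup_{[n,n+N]}|\Q(\varphi)-q_n|$ is square summable. On $[n,n+N]$ we have $W=(V-q_n)+(q_n-\Q(\varphi))$. Therefore $W\in L^2(0,\infty)$.
\end{proof}

\end{document}
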